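\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{assumption}{Assumption}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Var}{\mathrm{Var}}

\title{\textbf{Learning a Simplex from Corrupted Samples\\ at the Minimax Rate in Polynomial Time}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Learning a simplex in $\R^d$ from uniformly distributed points is the basic model of linear unmixing. Maximum likelihood reaches total variation error $\varepsilon$ with about $d^2/\varepsilon$ observations, but no polynomial-time method has been shown to do so, and the known lower bound is of order $d/\varepsilon$. This paper closes both gaps, and allows an adversary to replace an unknown fraction $\eta$ of the $n$ observations. We regard each facet as a change plane and fit it by a smoothed likelihood whose bandwidth decreases to the order $d/n$. First, we show that the resulting polynomial-time estimator has error $O(\eta+d^2/n)$ for every simplex, without logarithmic factors. Second, we show that no estimator improves on this bound by more than an absolute constant factor.
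\end{abstract}

\section{Introduction}

Many measurements are convex combinations of a few unknown sources. Examples are the pixels of a hyperspectral image and the expression profiles of tissues that contain several cell types. Such data lie in a simplex whose vertices are the sources, and recovering the simplex is called unmixing. A standard method is to look for the smallest simplex that encloses the data \citep{craig}.

This paper studies the basic probabilistic model of unmixing. Let $P_S$ be the uniform distribution on an unknown simplex $S\subset\R^d$. We draw $n$ points from $P_S$, and an adversary replaces at most $\eta n$ of them. The goal is to compute a simplex $\widehat S$ for which the total variation distance $\TV(P_{\widehat S},P_S)$ is small. This loss is affine invariant, and it adds up the errors of all $d+1$ facets.

Efficient algorithms are available when some observations lie close to the vertices \citep{agkm}, which does not happen for uniform samples in high dimension. \citet{fjk} asked whether a simplex can nevertheless be learned in polynomial time. \citet{agr} showed that it can, using third moments and a reduction to independent component analysis. The sample size of their method is a polynomial of high degree. Even the optimal rate $\sqrt{d/n}$ per direction for general independent component analysis \citep{ay}, summed over the facets, would call for $d^3/\varepsilon^2$ observations.

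Three lines of work are closest to ours. For $\eta=0$, \citet{najafi} proved that maximum likelihood needs $O((d^2/\varepsilon)\log(d/\varepsilon))$ observations. They also analyzed the global optimum of a softened likelihood. Neither estimator is known to be computable in polynomial time. \citet{saberi23,saberi25} studied additive Gaussian noise, and for noiseless data they obtained a lower bound of order $d/\varepsilon$. For $\eta>0$, \citet{jkv} learned affine images of the \emph{cube} with error $O(\eta)$ from polynomially many observations. Earlier robust moment methods \citep{kss} control each direction separately and lose a factor of $d$ in total variation. To our knowledge, three questions have remained open for simplices. What is the minimax rate? Can it be attained in polynomial time? Can a polynomial-time method have a dimension-free error under corruption?

We answer all three. The minimax rate is
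\begin{equation}\label{rate}
\min\{1,\ \eta+d^2/n\}
\end{equation}
up to absolute constants. A polynomial-time estimator attains it without knowing $\eta$ (Proposition \ref{main}), and no estimator does better (Proposition \ref{lower}).

The method comes from the analysis of the change-plane Cox model by \citet{takeishi}. There the indicator of a halfspace is smoothed with a bandwidth $h$ barely above $1/n$. The sample score is controlled uniformly by an inequality that exploits the small mass of a band of width $h$. The score is then projected on the direction of the error, and a small-ball bound shows that it cannot vanish at distances much larger than $h$. A facet is a change plane for the density, and Proposition \ref{step} carries out these three steps for a facet, with $h$ as small as a multiple of $d/n$.

The paper makes three contributions. First, for uncorrupted data it reduces the sample size of polynomial-time learning to $O(d^2/\varepsilon)$, which also removes the logarithm from the bound known for maximum likelihood. Second, it obtains the optimal dependence on $\eta$ at the same sample size. The obstacle is that one corrupted point can disturb many facets, each at a different and unknown scale. We remove it with one semidefinite program over all facets and scales (Proposition \ref{round}). In contrast, error $O(\eta)$ for a Gaussian mean is out of reach of efficient statistical query algorithms \citep{dks}. Lastly, it raises the lower bound from $d/\varepsilon$ to $d^2/\varepsilon$, by comparing the model with a density smoothed at the same bandwidth.

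Several ingredients are borrowed. The lifting to exponential variables is due to \citet{agr}, and a soft penalty on excluded points appears in \citet{najafi}. Our initial estimator combines the filter of \citet{dkk} with the random contraction of \citet{mss}. A ramp loss on a band, together with spectral outlier removal, was used for classification by \citet{abl}. The idea of exposing outliers through pairs of facets is due to \citet{jkv}. Lemma \ref{prune} is a version of results of \citet{csv} and \citet{dkp}. The randomization in Step 3 follows the max-information argument of \citet{dwork}, and Step 4 uses the selection rule of \citet{lepski}.

Section 2 defines the model, the estimator and the notation. Section 3 treats the initial estimator. Section 4 gives the convergence rate and the lower bound, and Section 5 concludes. Appendix A.1 proves the propositions, and Appendix A.2 contains the auxiliary results.

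\section{Model and Estimator}

\begin{assumption}\label{model}
(a) $S\subset\R^d$ is a simplex with affinely independent vertices $p_1,\dots,p_k$, where $k:=d+1$, and $X^\circ_1,\dots,X^\circ_n$ are i.i.d.\ with law $P_S$. (b) An adversary who knows $S$, the sample and the procedure replaces at most $\eta n$ of the points by arbitrary points. We observe the result $X_1,\dots,X_n$.
\end{assumption}

Nothing is assumed about the position, size or shape of $S$. Let $o_i$ be the indicator that point $i$ was replaced.

We draw independent $\mathrm{Gamma}(k,1)$ variables $G_i$ and put $Y_i:=G_i(1,X_i)\in\R^k$. The barycentric coordinates of $X_i^\circ$, multiplied by $G_i$, are independent standard exponential variables $E_{i1},\dots,E_{ik}$. Hence
\begin{equation}\label{lift}
Y_i^\circ:=G_i(1,X_i^\circ)=\sum_{j=1}^k E_{ij}\,(1,p_j).
\end{equation}
Each $E_j$ is a linear function of $Y^\circ$ that vanishes on the cone over the $j$th facet. We estimate these functions up to positive factors.

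The procedure takes a confidence parameter $t\ge k$. It uses the constants $\omega:=10^{-3}$, $h_0:=2^{-6}$ and $\kappa:=10^{-7}$, and sufficiently large absolute constants $C_1,\Lambda,C_2,C_3,C_4$, chosen in this order. We write $P_n$ for an average over $i=1,\dots,n$, and call a number dyadic if it is an integer power of two.

\medskip\noindent\emph{Step 1: initial estimator.}
Start with the weights $w_i=1$. Let $P_w$ be the distribution with masses proportional to $w_i$ at $Y_i$. Let $\mu_w$ and $\Sigma_w$ be its mean and covariance, and put $z(y):=\Sigma_w^{-1/2}(y-\mu_w)$ and $z_i:=z(Y_i)$. Among symmetric matrices $A$ with $\|A\|_F=1$, maximize $P_wq_A^2$, where $q_A:=z^\top Az-\tr A$. This is an eigenvalue problem. If the maximum exceeds $C_1$, multiply each positive $w_i$ by
\[
1-q_A(z_i)^2\big/\max_{l:\,w_l>0}q_A(z_l)^2
\]
and repeat. Otherwise stop, and keep the map $z$ fixed from now on.

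Put $\widehat T:=P_wz^{\otimes3}$. For $n(2k)^{20}$ independent standard Gaussian vectors $g$, compute a unit eigenvector $v$ for the largest eigenvalue of the matrix $\widehat T(\cdot,\cdot,g)$. Among all the vectors $\pm v$, retain those at which the cubic form of $\widehat T$ is at least $2-\omega^2/8$. Let $v_1,\dots,v_k$ be a maximal $1/2$-separated subset of the retained vectors.

\medskip\noindent\emph{Step 2: smoothed fit of one facet.}
Write $f_\theta(z):=1+\theta^\top z$ and $\tilde z:=(1,z)$. The likelihood rewards moving a facet inward and puts an infinite penalty on the event $f_\theta<0$. We linearize the reward and replace the penalty by the ramp $(f_\theta/h)_-$, where $x_-:=\max\{-x,0\}$. Given a current value $\theta^0$, a bandwidth $h$ and weights $w\in[0,1]^n$, define
\begin{align}
\mathcal W&:=\big\{a\in\R^n:\ 0\le a_i\le w_i1\{|f_{\theta^0}(z_i)|\le\Lambda h\},\ \ P_n\,a\tilde z\tilde z^\top\preceq\Lambda hI\big\},\label{W}\\
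L(\theta)&:=\max_{a\in\mathcal W}P_n\,a\,(f_\theta/h)_-.\notag
\end{align}
The update for facet $j$ is any solution of the convex program
\begin{equation}\label{update}
\theta^+\in\mathop{\mathrm{arg\,min}}_{|\theta-\theta^0|\le h}\ \big\{L(\theta)-\kappa\,v_j^\top\theta\big\}.
\end{equation}
The \emph{fit at level $H$} starts at $v_j$ and applies \eqref{update} with $h=h_0,h_0/2,\dots$, down to the smallest dyadic $h\ge H/(100k)$.

\medskip\noindent\emph{Step 3: a round at level $H$.}
The input is a collection $\theta_1,\dots,\theta_k$. Draw independent $\gamma_j$ uniformly from $[1,2]$ and $U_j$ uniformly from the unit ball of $\R^{k+1}$, and put
\[
\bar f_j:=\gamma_j\big(f_{\theta_j}+(H/k)\,U_j^\top\tilde z\big).
\]
Let $\varphi$ be the vector of the indicators $\varphi_{j,s}:=1\{|\bar f_j|\le s\}$, for $j\le k$ and dyadic $s\in[H/(100k),C_2H]$. Maximize $P_nw$ over $w\in[0,1]^n$ and symmetric matrices $\Gamma$, subject to
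\begin{equation}\label{sdp}
P_n\,w\varphi\varphi^\top\preceq\Gamma,\qquad
0\le\Gamma_{(j,s),(l,s')}\le
\begin{cases}C_3\,ss'&j\ne l,\\ C_3\min\{s,s'\}&j=l.\end{cases}
\end{equation}
The output consists of the $k$ fits at level $H$, computed with these weights.

\medskip\noindent\emph{Step 4: iteration and output.}
Let $H_r:=kh_02^{-r}$, and let $R\ge0$ be the first index with $H_R<C_4kt/n$. Put $\theta^{(0)}:=(v_1,\dots,v_k)$. For $r<R$, obtain $\theta^{(r+1)}$ from $\theta^{(r)}$ by a round at level $H_r$. Define $D(\theta,\vartheta):=\sum_j|\theta_j-\vartheta_j|$. Choose the largest $\hat r\le R$ such that $D(\theta^{(\hat r)},\theta^{(r)})\le2H_r$ for all $r\le\hat r$. Let $\hat\theta_j$ be the orthogonal projection of $\theta^{(\hat r)}_j$ on $\{\theta:f_\theta(z(0))=0\}$. The estimator is
\[
\widehat S:=\big\{x\in\R^d:\ f_{\hat\theta_j}(z(1,x))\ge0\text{ for all }j\big\}.
\]
If a step is undefined or this set is not a simplex, we return a fixed simplex.

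\medskip
The filter in Step 1 ends after at most $n$ iterations, since each iteration sets a weight to zero. There are $O(\log n)$ rounds, and each uses $O(k\log n)$ updates. Program \eqref{sdp} is semidefinite, and so is the evaluation of $L$ and of a subgradient. It suffices to solve all programs to inverse polynomial accuracy, because the inequalities in which they are used have slack of order at least $1/n$. The running time is therefore polynomial in $n$ and $d$, in the usual model of real arithmetic.

In what follows, $c$ and $C$ are positive absolute constants that may change from line to line. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, $e_j$ for the coordinate vectors, and $\one$ for the vector of ones. The symbol $P$ denotes the law of an uncorrupted lifted point and expectation under it. Data-dependent coefficients are held fixed under $P$. Inside $P_n$, functions of $z$ are evaluated at the observed points and functions of $E$ at the uncorrupted ones.

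\section{Accuracy of the Initial Estimator}

The bound \eqref{rate} has content only when it is small, so we may work under the following condition.

\begin{assumption}\label{small}
$t\ge k$ and $\eta+kt/n\le c_*$, where $c_*$ is a sufficiently small absolute constant, chosen after all the others.
\end{assumption}

Since $z$ is affine, \eqref{lift} gives a vector $m$ and a matrix $B$ such that
\begin{equation}\label{mB}
z(Y^\circ)=m+B(E-\one).
\end{equation}
The next proposition shows that a constant multiple of $d^2$ observations locates every facet to constant accuracy.

\begin{proposition}\label{initial}
Suppose Assumptions \ref{model} and \ref{small} hold. With probability at least $1-e^{-t}/4$, Step 1 returns exactly $k$ vectors and, after relabelling,
\[
|m|\le\omega,\qquad\|B^\top B-I\|\le\omega,\qquad\max_j|v_j-Be_j|\le\omega.
\]
\end{proposition}

On this event, put $\beta_j:=(1-(B^{-1}m)_j)^{-1}$ and $\theta_j^*:=\beta_jB^{-\top}e_j$. Then
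\begin{equation}\label{truth}
f_{\theta_j^*}(z(Y^\circ))=\beta_jE_j,\qquad|\beta_j-1|\le2\omega,\qquad|\theta_j^*-v_j|\le h_0.
\end{equation}
Thus $\theta_j^*$ represents the $j$th facet. Moreover, $\tilde z$ is the image of $\tilde E:=(1,E-\one)$ under a matrix with singular values in $[0.99,1.01]$.

\section{Convergence Rate of the Estimator}

We first consider one update. It halves the error unless too much mass has been removed from, or added to, a band of width comparable to $h$.

\begin{proposition}\label{step}
Suppose Assumptions \ref{model} and \ref{small} hold. There are an absolute constant $c_0>0$ and an event $\mathcal E$ of probability at least $1-3e^{-t}/4$, determined by the lifted sample and Step 1, on which the following holds. For every $j$, every dyadic $h\in[C_4t/(100n),h_0]$, every $w\in[0,1]^n$ and every $\theta^0$ with $|\theta^0-\theta_j^*|\le h$, the update \eqref{update} satisfies $|\theta^+-\theta_j^*|\le h/2$, unless
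\begin{itemize}
\item[(i)] $P_n\{1-w(1-o)\}1\{E_j\le h\}>c_0h$, or
\item[(ii)] $P_n\,ao>c_0h$ for some $a\in\mathcal W$.
\end{itemize}
\end{proposition}

With $w=1$, neither exception can occur when $h\ge\eta/c_0$. Steps 1 and 2 alone therefore estimate each facet with error $O(\eta+t/n)$. This is enough for uncorrupted data, but the errors add up to $d\eta$ in general. The constraints \eqref{sdp} prevent the same corrupted points from causing exception (ii) for many facets.

\begin{proposition}\label{round}
Suppose Assumptions \ref{model} and \ref{small} hold, and let $H_r\ge C_4(\eta+kt/n)$. The probability that $\mathcal E$ occurs, $D(\theta^{(r)},\theta^*)\le H_r$ and $D(\theta^{(r+1)},\theta^*)>H_r/2$ is at most $\exp(-cn\min\{H_r,1\})$.
\end{proposition}

Iterating this bound gives the main result.

\begin{proposition}\label{main}
Suppose Assumption \ref{model} holds, and let $t\ge d+1$. The estimator $\widehat S$ is computed in polynomial time without knowledge of $\eta$, and with probability at least $1-e^{-t}$,
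\[
\TV(P_{\widehat S},P_S)\le C\Big(\eta+\frac{dt}{n}\Big).
\]
In particular, the choice $t=d+5$ gives error $O(\eta+d^2/n)$ with probability at least $0.99$.
\end{proposition}

The last proposition shows that both terms are necessary, whatever the computing time.

\begin{proposition}\label{lower}
Let $d,n\ge1$ and $\eta\in[0,1]$. For every estimator $\widehat P$ of $P_S$, there are a simplex and an adversary satisfying Assumption \ref{model} such that
\[
\TV(\widehat P,P_S)\ge c\min\{1,\eta+d^2/n\}
\]
with probability at least $2/5$.
\end{proposition}

\section{Conclusion}

A simplex can be learned in total variation from $\Theta(d^2/\varepsilon)$ observations in polynomial time, even when a fraction of order $\varepsilon$ of them is corrupted. Computational efficiency therefore costs at most a constant factor in this problem.

The result has two limitations. The constants and the exponent of the running time are large, and we have not evaluated the procedure numerically. In addition, the uncorrupted points must be exactly uniform on the simplex. We do not obtain the rate under the additive noise studied by \citet{saberi25}. We also do not treat the cube, for which the third moments used in Step 1 vanish.

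\appendix
\section{Proofs}

\subsection{Proofs of the Propositions}

\begin{proof}[Proof of Proposition \ref{initial}]
Let $\zeta$ be a small absolute constant, and assume $\eta\le\zeta$. Polynomials of degree at most two in $k$ variables form a space of dimension $O(k^2)$. By Lemmas \ref{facts}(b) and \ref{prune} and Assumption \ref{small}, two properties hold outside an event of probability $e^{-t}/8$.

First, the empirical measure of the $Y_i^\circ$ is within $\zeta$ of $P$ on all sets $\{p\le0,\ \tilde p\le0\}$, where $p$ and $\tilde p$ are such polynomials. Second, there is $w^*\in[0,1]^n$ with $P_n(1-w^*)\le C\zeta$ and
\begin{equation}\label{goodvar}
P_n\,w^*\{p(Y^\circ)-Pp\}^2\le C\,\Var_P(p)\quad\text{for all such }p.
\end{equation}
Put $\pi:=w^*(1-o)$, so that $P_n(1-\pi)\le C\zeta$.

\underline{(a) The filter.} We prove by induction that
\begin{equation}\label{invariant}
P_n\,\pi(1-w)\le P_n(1-\pi)(1-w).
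\end{equation}
It holds at the start. Whenever it holds, $P_n(1-w)\le C\zeta$, and so
\begin{equation}\label{close}
|(P_w-P)\{p\le0,\ \tilde p\le0\}|\le C\zeta\quad\text{for all }p,\tilde p.
\end{equation}
In particular, $P_w$ is not supported on a hyperplane, and $z$ is well defined.

For a unit vector $v$, Chebyshev's inequality and \eqref{close} give $P(|v^\top z|\le2)\ge1/2$. By Lemma \ref{facts}(a), the standard deviation of $v^\top z$ under $P$ is at most $8$. Chebyshev's inequality then gives $|v^\top m|\le14$. Hence $\|B\|+|m|\le C$ in \eqref{mB}. The coordinates of $E$ are independent with bounded fourth moments, so $\Var_P(q)\le C$ for every $q=q_A$ with $\|A\|_F=1$.

Write $V:=P_wq^2$ and $b:=Pq$. Since $P_wq=0$,
\[
0=P_n\,\pi w(q-b)+b\,P_n\,\pi w+P_n(1-\pi)wq.
\]
We have $P_n\pi w\ge1/2$. By \eqref{goodvar} and the Cauchy--Schwarz inequality, $|b|\le C+C\sqrt{\zeta V}$. It follows that $P_n\pi wq^2\le C+C\zeta V$, where $C$ does not depend on $C_1$. If $V>C_1$, with $C_1$ large and $\zeta$ small, this is at most $V/4\le P_nwq^2/2$. The filter removes weight in proportion to $wq^2$, so it preserves \eqref{invariant}.

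\underline{(b) Moments at termination.} Let $\ell:=v^\top z$ with $|v|=1$, and let $q=q_A$ with $\|A\|_F=1$. Both $q^2$ and $\ell^4$ have bounded expectations under $P$ by part (a). They also have bounded expectations under $P_w$ by the stopping rule, since $\ell^2-1=q_{vv^\top}$.

Let $[x]_K$ denote $x$ truncated to $[-K,K]$, so that $[x]_K=K-\int_{-K}^K1\{x\le s\}\,ds$. By \eqref{close}, the two expectations of $[\ell]_K[q]_{K^2}$ differ by at most $CK^3\zeta$. Also,
\[
\big|\ell q-[\ell]_K[q]_{K^2}\big|\le(\ell^2|q|+q^2)/K.
\]
Take $K=\zeta^{-1/4}$ and put $\epsilon:=\zeta^{1/4}$. Then $|(P_w-P)\ell q|\le C\epsilon$. The same argument applies to $\ell$ and $q$ separately. Since $P_w\ell=P_wq=0$, we obtain $|m|\le C\epsilon$ and $\|BB^\top-I\|\le C\epsilon$. Thus $\|B-O\|\le C\epsilon$ for an orthogonal matrix $O$, whose columns we denote by $O_j$.

The third central moment of $E_j$ is $2$. Hence
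\[
P\ell q=2\sum_j(B^\top v)_j(B^\top AB)_{jj}+2v^\top BB^\top Am+(v^\top m)Pq,
\]
and the last two terms are $O(\epsilon)$. We have $|\sum_jx_jM_{jj}|\le|x|\,\|M\|_F$ for every vector $x$ and matrix $M$. So replacing $B$ by $O$ changes the first term by $O(\epsilon)$. Finally, $P_w\ell q=\langle\widehat T,v\otimes A\rangle$. Therefore
\begin{equation}\label{tensor}
\widehat T=2\sum_jO_j^{\otimes3}+F,\qquad\sup_{|v|=1}\|F(\cdot,\cdot,v)\|_F\le C\epsilon,
\end{equation}
where $F$ is a symmetric tensor.

\underline{(c) Decomposition.} Fix $j$, and write $g=xO_j+g^\perp$ with $g^\perp$ orthogonal to $O_j$ and independent of $x$. The slices of $F$ in any orthonormal basis satisfy $\|\sum_lF_l^2\|\le C\epsilon^2$, by \eqref{tensor}. By Lemma \ref{facts}(d), Markov's inequality and a union bound, with probability at least $1/2$,
\[
\|F(\cdot,\cdot,g^\perp)\|\le C\epsilon\sqrt{\log2k}\quad\text{and}\quad\max_{l\ne j}|g^\top O_l|\le3\sqrt{\log2k}.
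\]
Independently, $x\ge6\sqrt{\log2k}$ with probability at least $c(2k)^{-19}$.

When both events occur, $\widehat T(\cdot,\cdot,g)$ is within $C\epsilon x$ of a matrix with top eigenvector $O_j$ and eigengap at least $x$. By the Davis--Kahan theorem, its top eigenvector is within $C\epsilon$ of $\pm O_j$. For small $\epsilon$, the version with the correct sign is retained. This happens for every $j$ in some trial, except with probability $ke^{-cn}\le e^{-t}/8$.

Conversely, a retained $v$ satisfies $2\sum_j(v^\top O_j)^3\ge2-\omega^2/4$. This implies $\max_jv^\top O_j\ge1-\omega^2/8$, so $v$ is within $\omega/2$ of some $O_j$. A maximal $1/2$-separated subset thus contains exactly one vector near each $O_j$. Taking $\zeta$ small enough proves the proposition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
\underline{(a) The event $\mathcal E$.} For each $j$ and each dyadic $h$ in the stated range, consider the band $\mathcal B:=\{E_j\le h/200\}$. Let $N$ be the number of indices $i$ with $E_i\in\mathcal B$. Given these indices, the corresponding points are i.i.d.\ from $P(\cdot\mid\mathcal B)$. Under this law, the second moment matrix of $\tilde E$ is at most $2I$. By Chernoff's bound and Lemmas \ref{facts}(b) and \ref{prune}, the following hold except with probability $Ce^{-cnh}$.
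\begin{itemize}
\item[(B1)] $nh/400\le N\le nh/100$.
\item[(B2)] On every intersection of three halfspaces, the empirical measure of these $N$ points is within $1/50$ of $P(\cdot\mid\mathcal B)$.
\item[(B3)] There are weights $w_i^*\in[0,1]$ on these points with $\sum(1-w_i^*)\le N/50$ and $\sum w_i^*\tilde E_i\tilde E_i^\top\preceq CNI$.
\end{itemize}
For large $C_4$, the failure probabilities sum over $j$ and $h$ to at most $e^{-t}/4$. Let $\mathcal E$ be the intersection of these events with those of Proposition \ref{initial} and Lemma \ref{overlap}. In that lemma we take $\alpha=c_0/2$, with $c_0$ chosen below.

Assume that $\mathcal E$ occurs and that neither (i) nor (ii) holds. Write $\theta^*:=\theta_j^*$ and $u^0:=\theta^0-\theta^*$.

\underline{(b) The loss at the truth.} By \eqref{truth}, uncorrupted points contribute nothing to $L(\theta^*)$. A corrupted point with $a_i>0$ has $(f_{\theta^*}(z_i))_-\le\Lambda h+|u^{0\top}z_i|$. By the Cauchy--Schwarz inequality and \eqref{W},
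\begin{equation}\label{atruth}
L(\theta^*)\le\big(\Lambda c_0+\sqrt{\Lambda c_0}\big)h.
\end{equation}

\underline{(c) The loss along the direction of the error.} Let $\theta=\theta^*+u$ with $h/2\le|u|\le2h$. We show that
\begin{equation}\label{away}
L(\theta)-\kappa v_j^\top u\ge\kappa h/200.
\end{equation}
If $v_j^\top u\le-|u|/100$, this follows from $L\ge0$.

Otherwise, put $x:=B^\top u$, and let $x_{-j}$ be $x$ without its $j$th coordinate. Proposition \ref{initial} gives $x_j\ge-0.011|u|$ and $0.99|u|\le|x|\le1.01|u|$. For an uncorrupted point,
\[
f_\theta=(\beta_j+x_j)E_j+u^\top m-x_j+W,\qquad W:=\sum_{l\ne j}x_l(E_l-1).
\]
The variable $W$ is independent of $E_j$. By Lemma \ref{facts}(a), $W\le-|x_{-j}|/10$ with probability at least $1/4$. Moreover,
\[
x_j+|x_{-j}|/10-u^\top m\ \ge\ |x|/10+x_j-|x_j|/10-\omega|u|\ \ge\ |u|/20\ \ge\ h/40.
\]
On $\mathcal B$, we have $(\beta_j+x_j)E_j\le h/100$. Hence $P(f_\theta\le-h/100\mid\mathcal B)\ge1/4$.

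Next, $f_{\theta^0}=\beta_jE_j+u^{0\top}z$, and the second moment of $u^{0\top}z$ on $\mathcal B$ is at most $3h^2$. Therefore $P(|f_{\theta^0}|>\Lambda h\mid\mathcal B)\le1/50$ when $\Lambda\ge20$. Define
\[
a_i:=w_i(1-o_i)w_i^*\,1\{E_i\in\mathcal B,\ f_\theta(z_i)\le-h/100,\ |f_{\theta^0}(z_i)|\le\Lambda h\}.
\]
By (B1) and (B3), $a\in\mathcal W$ for large $\Lambda$. By (B1)--(B3) and the failure of (i),
\[
P_na\ge\frac Nn\Big(\frac14-\frac3{50}\Big)-c_0h\ge\frac h{5000},
\]
provided $c_0\le1/5000$. Thus $L(\theta)\ge2\cdot10^{-6}h$. Since $\kappa v_j^\top u\le2\cdot10^{-7}h$, \eqref{away} follows.

Choose $c_0$ so small that the right-hand side of \eqref{atruth} is below $\kappa h/200$. The point $\theta^*$ is feasible in \eqref{update}, and every feasible point is within $2h$ of it. By \eqref{away}, every feasible point at distance at least $h/2$ from $\theta^*$ has a larger objective than $\theta^*$. This proves the proposition.
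\end{proof}

\begin{proof}[Proof of Proposition \ref{round}]
Write $H:=H_r$, $\rho:=H/k$ and $\delta_j:=|\theta_j^{(r)}-\theta_j^*|$. Put $\zeta:=c_1\min\{H,1\}$, where $c_1$ is a small constant fixed in part (c), before $C_4$. We work on the event that $\mathcal E$ occurs and $\sum_j\delta_j\le H$. This event is determined before the $\gamma_j$ and $U_j$ of this round are drawn. A fit moves at most $2h_0$ from $v_j$, so $\delta_j\le3h_0$. Also $\rho\le h_0$.

\underline{(a) The weights discard few points.} As a function of an uncorrupted point,
\[
\bar f_j=\lambda_j(E_j+y_j^\top\tilde E),
\]
where $\lambda_j:=\gamma_j\beta_j$ and $y_j\in\R^{k+1}$. Condition on everything that precedes the round. Then all the $\lambda_j$ and $y_j$ are independent. Each $\lambda_j$ is uniform on a subinterval of $[0.9,3]$ of length at least $0.9$. Each $y_j$ is uniform on an ellipsoid that contains a ball of radius $\rho/2$ and lies in $\{|y|\le2(\delta_j+\rho)\}$.

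The integers $n_j:=\lceil\delta_j/\rho\rceil+1$ are positive and sum to at most $3k$. There are at most $2^{3k}$ integer vectors with these two properties. Define a nonrandom distribution $\nu$ by choosing one of them uniformly, and then choosing each $(\lambda_j,y_j)$ uniformly from $[0.9,3]\times\{|y|\le2n_j\rho\}$. The conditional law of $(\lambda_j,y_j)_{j\le k}$ has a density with respect to $\nu$ that is at most
\begin{equation}\label{ratio}
2^{3k}\prod_j3(4n_j)^{k+1}\le e^{Ck^2},
\end{equation}
by the inequality of arithmetic and geometric means.

For fixed $(\lambda_j,y_j)_{j\le k}$, the vectors $\varphi$ evaluated at the uncorrupted sample are i.i.d. Their dimension is at most $Ck\log2k\le\zeta n$. By Lemma \ref{prune}, except with probability $e^{-\zeta n}$, there are weights $w^*$ with
\[
P_n(1-w^*)\le C\zeta,\qquad P_n\,w^*(1-o)\varphi\varphi^\top\preceq C\,P\varphi\varphi^\top.
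\]
The exceptional event can be taken to depend only on the uncorrupted sample and the parameters. By \eqref{ratio} and Fubini's theorem, the same conclusion holds for the random parameters, except with probability $e^{Ck^2-\zeta n}\le e^{-\zeta n/2}$. The last inequality uses that $C_4$ is large and $c_*$ is small. We exclude this exceptional event, and the rest of the proof is deterministic.

We have $|y_j|\le8h_0=1/8$. For $j\ne l$, the pair $(\bar f_j,\bar f_l)$ is therefore log-concave under $P$, with covariance at least $I/4$. By Lemma \ref{facts}(a), $P\varphi_{j,s}\le Cs$ and $P\varphi_{j,s}\varphi_{l,s'}\le Css'$. Hence $w^*(1-o)$ and $\Gamma=CP\varphi\varphi^\top$ are feasible in \eqref{sdp} when $C_3$ is large. The optimal weights $w$ consequently satisfy
\begin{equation}\label{loss}
P_n\{1-w(1-o)\}\le2\eta+C\zeta.
\end{equation}

\underline{(b) The first unsuccessful update.} Call an update for facet $j$ successful if its output is within $h/2$ of $\theta_j^*$. If all updates for this facet are successful, its final error is at most $H/(100k)$.

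Otherwise, let $h_j$ be the bandwidth of the first unsuccessful update. The starting point of that update is within $h_j$ of $\theta_j^*$, by \eqref{truth} and the success of the earlier updates. This update and all later ones move by at most $2h_j$ in total. So the final error is at most $3h_j$.

By Proposition \ref{step}, exception (i) or (ii) holds at bandwidth $h_j$. Let $J_1$ contain the unsuccessful facets for which (i) holds, and let $J_2$ contain the other unsuccessful facets. With $A_i:=\sum_{j\in J_i}h_j$,
\begin{equation}\label{account}
D(\theta^{(r+1)},\theta^*)\le H/100+3A_1+3A_2.
\end{equation}

\underline{(c) Bound on $A_1$.} Sum (i) over $J_1$, and apply Lemma \ref{overlap} and \eqref{loss}. This gives
\[
c_0A_1\le C(1+A_1)(\eta+\zeta)+c_0A_1/2.
\]
For small $c_1$ and $c_*$, it follows that $A_1\le C(\eta+\zeta)\le C\eta+H/100$.

\underline{(d) Bound on $A_2$.} Let $j\in J_2$, and let $\theta^0$ and $a$ be as in exception (ii) at bandwidth $h_j$. Then $h_j<\eta/c_0\le H$. The function $\bar f_j/\gamma_j-f_{\theta^0}$ is linear in $\tilde z$, with a coefficient vector of norm at most $b_j:=h_j+\delta_j+\rho$. By \eqref{W},
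\[
P_n\,a\,1\{|\bar f_j/\gamma_j-f_{\theta^0}|>Kb_j\}\le\Lambda h_j/K^2=c_0h_j/2,\qquad K:=\sqrt{2\Lambda/c_0}.
\]
Let $s_j$ be the smallest dyadic number that is at least $2(\Lambda+K)b_j$. Since $\rho\le b_j\le3H$, this scale appears in $\varphi$ when $C_2\ge12(\Lambda+K)$. On the support of $a$ we have $|f_{\theta^0}|\le\Lambda h_j$, and $a\le w$. Hence (ii) implies
\[
P_n\,wo\,\varphi_{j,s_j}\ge c_0h_j/2.
\]

Put $Z:=\sum_{j\in J_2}\varphi_{j,s_j}$ and $s:=\sum_{j\in J_2}s_j$, so that $s\le C(A_2+H)$. The constraints \eqref{sdp} give $P_nwZ^2\le C_3(s+s^2)$. By the Cauchy--Schwarz inequality,
\[
c_0A_2/2\le P_n\,woZ\le\{\eta\,C_3(s+s^2)\}^{1/2}.
\]
Thus, for small $c_*$,
\[
A_2\le C\sqrt{\eta(A_2+H)}+C\sqrt\eta\,(A_2+H)\le(A_2+H)/100+C\eta.
\]
Substituting the bounds on $A_1$ and $A_2$ in \eqref{account} gives $D(\theta^{(r+1)},\theta^*)\le H/10+C\eta$. This is at most $H/2$ when $C_4$ is large.
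\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
The running time was bounded in Section 2. If Assumption \ref{small} fails, the error bound is trivial for large $C$. Suppose it holds.

Let $r^*\le R$ be the first index with $H_{r^*}<C_4(\eta+kt/n)$. On $\mathcal E$, \eqref{truth} gives $D(\theta^{(0)},\theta^*)\le H_0$. The failure probabilities in Proposition \ref{round}, summed over $r<r^*$, are at most
\[
(1+\log_2k)e^{-cn}+Ce^{-cC_4kt}\le e^{-t}/4.
\]
So with probability at least $1-e^{-t}$, we have $D(\theta^{(r)},\theta^*)\le H_r$ for all $r\le r^*$. The index $r^*$ then passes the test in Step 4. Hence $\hat r\ge r^*$ and $D(\theta^{(\hat r)},\theta^*)\le3H_{r^*}$.

By \eqref{truth}, $f_{\theta_j^*}(z(0))=0$. The projection in Step 4 therefore does not increase the errors, and it makes $f_{\hat\theta_j}(z(y))$ linear in $y$. With $u_j:=\hat\theta_j-\theta_j^*$, we obtain
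\[
f_{\hat\theta_j}/\beta_j=(e_j+\Delta_j)^\top E,\qquad\Delta_j=B^\top u_j/\beta_j,\qquad\Delta_j^\top\one=u_j^\top m/\beta_j.
\]
Thus $\sum_j(|\Delta_j|+|\Delta_j^\top\one|)\le6H_{r^*}$. Lemma \ref{tv} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
It suffices to prove the two terms separately.

\underline{(a) The terms $\eta$ and $1/n$.} Take simplices $S_0\subset S_1$ with $\vol(S_0)=(1-\alpha)\vol(S_1)$. Their distance is $\alpha$. Let $\alpha=\eta/10$. By Markov's inequality, a sample from $S_1$ has at most $\eta n$ points outside $S_0$ with probability at least $0.9$. In that case the adversary replaces them by independent points from $P_{S_0}$. The law of the data is then within $0.1$ of $P_{S_0}^n$. Under one of the two simplices, any estimator therefore errs by at least $\alpha/2$ with probability at least $0.45$.

The same conclusion holds for $\alpha=1/(10n)$ without an adversary. This proves the term $d^2/n$ when $k$ is below any fixed constant.

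\underline{(b) A packing for large $k$.} Let $p:=\lfloor k/4\rfloor$ and $h:=c_2\min\{k/n,1/k\}$, where $c_2$ is a small constant. By the Varshamov--Gilbert bound, there are at least $2^{p^2/8}$ matrices $\Omega\in\{\pm1\}^{p\times p}$, any two of which differ in at least $p^2/8$ entries. For each of them, let $A$ be the $k\times k$ matrix that has the block
\[
p^{-1/2}\,\Omega\otimes\begin{pmatrix}1&-1\\-1&1\end{pmatrix}
\]
in rows $1,\dots,2p$ and columns $2p+1,\dots,4p$, and zeros elsewhere. All row and column sums of $A$ vanish, and the product of any two such matrices is zero.

The columns of $I+hA$ are the vertices of a simplex $S_A$ in $\{y:\one^\top y=1\}$, which we identify with $\R^d$. If $Y:=(I+hA)E$, then $Y/\one^\top Y$ has law $P_{S_A}$.

Let $\tilde A\ne A$. The point $Y/\one^\top Y$ lies outside $S_{\tilde A}$ exactly when $(I-h\tilde A)Y=E+hW$ has a negative coordinate, where $W:=(A-\tilde A)E$. The vector $W$ is independent of $E_1,\dots,E_{2p}$ and vanishes beyond coordinate $2p$. Therefore
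\[
\TV(P_{S_A},P_{S_{\tilde A}})\ge\Ex(1-e^{-hV}),\qquad V:=\sum_{l\le2p}(W_l)_-.
\]
Each $W_l$ is centered, with variance $\sigma_l^2\le8$, and $\sum_l\sigma_l^2\ge2p$. Lemma \ref{facts}(a) gives $\Ex V\ge\sum_l\sigma_l/40\ge cp$. Also $\Ex V^2\le Cp^2$. By the Paley--Zygmund inequality, the distance is at least $chk$.

\underline{(c) A smoothed reference density.} Let $Q$ be the product measure on $\R^k$ whose marginals have the density
\[
(1+h)^{-1}\big(e^{-y}1\{y\ge0\}+e^{y/h}1\{y<0\}\big).
\]
Since $\det(I+hA)=1$, the differential entropy of $Y$ is $k$. Also $\Ex\one^\top Y=k$. The Kullback--Leibler divergence of the law of $Y$ from $Q$ is therefore
\[
k\log(1+h)+(1+1/h)\sum_l\Ex(Y_l)_-.
\]
Here $Y_l=E_l+h(AE)_l$, where $(AE)_l$ is independent of $E_l$ and has second moment at most $2$. Integrating over $E_l$ gives $\Ex(Y_l)_-\le h^2\Ex(AE)_l^2/2\le h^2$. The divergence is thus at most $3kh$.

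If $A$ is chosen uniformly from the packing, its mutual information with $n$ observations is at most $3nkh\le3c_2k^2$. For small $c_2$ and large $k$, Fano's inequality shows that every test errs with probability at least $1/2$. By part (b), any estimator then has error at least $chk=cc_2\min\{k^2/n,1\}$ with probability at least $1/2$, for some $A$.
\end{proof}

\subsection{Auxiliary Results}

The first lemma states the published results used above.

\begin{lemma}\label{facts}
\begin{itemize}
\item[(a)] A centered log-concave variable $W$ with variance $\sigma^2>0$ has density at most $1/\sigma$, and $\Pr(W\le0)\ge1/e$. Hence $\Pr(W\le-\sigma/10)\ge1/4$. A log-concave vector in $\R^2$ with covariance at least $I/4$ has density at most $C$. Affine images of $E$ are log-concave.
\item[(b)] For an i.i.d.\ sample and a class of sets of VC dimension $V\ge1$, we have $\sup_A|(P_n-P)A|\le C\sqrt{(V+u)/n}$ with probability at least $1-e^{-u}$.
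\item[(c)] For an i.i.d.\ sample and a separable class of functions with values in $[0,b]$ and variances at most $v$, the variable $Z:=\sup_f|(P_n-P)f|$ satisfies $Z\le2\Ex Z+C(\sqrt{vu/n}+bu/n)$ with probability at least $1-e^{-u}$.
\item[(d)] For symmetric $k\times k$ matrices $F_l$ and independent standard Gaussian variables $g_l$, we have $\Ex\|\sum_lg_lF_l\|\le C\|\sum_lF_l^2\|^{1/2}\sqrt{\log2k}$.
\end{itemize}
\end{lemma}

\begin{proof}
See Section 5 of \citet{lv} for (a), Chapters 12 and 13 of \citet{blm} for (b) and (c), and \citet{tropp} for (d).
\end{proof}

\begin{lemma}\label{prune}
Let $\varphi_1,\dots,\varphi_n\in\R^N$ be i.i.d.\ with finite second moment matrix $\Sigma$, and let $N/n\le\zeta\le1$. With probability at least $1-e^{-\zeta n}$, there is $w\in[0,1]^n$ such that $P_n(1-w)\le C\zeta$ and $P_nw\varphi\varphi^\top\preceq C\Sigma$.
\end{lemma}

\begin{proof}
After restricting to the range of $\Sigma$, we may assume $\Sigma=I$. The function $\psi(x):=\min\{x^2,1/\zeta\}$ is $2\zeta^{-1/2}$-Lipschitz and vanishes at zero. Symmetrization and the contraction inequality give
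\[
\Ex\sup_{|g|\le1}|(P_n-P)\psi(g^\top\varphi)|\le8\zeta^{-1/2}\sqrt{N/n}\le8.
\]
These functions have means at most $1$, and their values and variances are at most $1/\zeta$. Apply Lemma \ref{facts}(c) with $u=\zeta n$. With the stated probability,
\[
P_n\psi(g^\top\varphi)\le C\max\{1,|g|^2\}\quad\text{for all }g.
\]
Let $M\succeq0$ have trace one, and average this inequality over $g\sim N(0,M)$. A standard Gaussian variable exceeds one in absolute value with probability above $1/4$. Hence $P_n\min\{\varphi^\top M\varphi,1/\zeta\}\le K$ for an absolute constant $K$.

The weights $w=1\{\varphi^\top M\varphi\le1/\zeta\}$ then satisfy $P_n(1-w)\le K\zeta$ and $P_nw\varphi^\top M\varphi\le K$. The last expression is bilinear in $(w,M)$. By the minimax theorem, a single $w\in[0,1]^n$ with $P_n(1-w)\le K\zeta$ works for all $M$.
\end{proof}

\begin{lemma}\label{overlap}
For every $\alpha\in(0,1)$ there is $K$, depending only on $\alpha$, such that the following holds with probability at least $1-e^{-t}/4$. For every $J\subset\{1,\dots,k\}$, all dyadic $h_j\ge Kt/n$ $(j\in J)$, and every $x\in[0,1]^n$,
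\[
\sum_{j\in J}P_n\,x1\{E_j\le h_j\}\le K(1+A)P_nx+\alpha A,\qquad A:=\sum_{j\in J}h_j.
\]
\end{lemma}

\begin{proof}
Fix a nonempty $J$ and the $h_j$. Put $Z:=\sum_{j\in J}1\{E_j\le h_j\}$, $\tau:=K(1+A)$ and $V:=Z1\{Z>\tau\}$. The left-hand side is at most $\tau P_nx+P_nV$. By independence, $\Ex e^{2Z}\le e^{7A}$. For large $K$,
\[
\Ex e^V-1\le e^{-\tau}\Ex e^{2Z}1\{Z\ge1\}\le2e^{-\tau}(e^{7A}-1)\le\alpha A/2.
\]
Chernoff's bound gives $\Pr(P_nV>\alpha A)\le e^{-\alpha nA/2}$. The sum of these bounds over all choices of $J$ and the $h_j$ is
\[
\Big(1+\sum_{\text{dyadic }h\ge Kt/n}e^{-\alpha nh/2}\Big)^k-1.
\]
Since $t\ge k$, this is at most $e^{-t}/4$ for large $K$.
\end{proof}

\begin{lemma}\label{tv}
Let $\Theta=I+\Delta$ be a $k\times k$ matrix, where the rows of $\Delta$ satisfy $\sum_j(|\Delta_j|+|\Delta_j^\top\one|)\le H\le1/10$. Let $\widehat S$ be the set of points whose barycentric coordinates $y$ with respect to $S$ satisfy $\Theta y\ge0$. Then $\widehat S$ is a simplex, and $\TV(P_{\widehat S},P_S)\le CH$.
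\end{lemma}

\begin{proof}
The nuclear norm of $\Delta$ is at most $H$, so $|\log\det\Theta|\le2H$. Let $s:=\Theta^{-\top}\one$. Then
\[
s-\one=-\Theta^{-\top}\Delta^\top\one=-\Delta^\top s.
\]
The first expression gives $|s-\one|\le2H$. The second gives $|\one^\top(s-\one)|\le H\max_ls_l\le2H$. Thus $s>0$, which shows that $\widehat S$ is a simplex, and $|\sum_l\log s_l|\le CH$. Since $\one^\top y=s^\top\Theta y$,
\[
\frac{\vol(\widehat S)}{\vol(S)}=\int_{\Theta y\ge0}e^{-\one^\top y}\,dy=\frac1{\det\Theta\,\prod_ls_l}=1+O(H).
\]

Next, let $W_j:=\sum_{l\ne j}\Delta_{jl}E_l$. It is independent of $E_j$, and $\Ex|W_j|\le C(|\Delta_j|+|\Delta_j^\top\one|)$. Therefore
\[
P_S(S\setminus\widehat S)\le\sum_j\Pr(E_j\le2|W_j|)\le2\sum_j\Ex|W_j|\le CH.
\]
The result follows from $\TV(P_{\widehat S},P_S)=1-\vol(S\cap\widehat S)/\max\{\vol(S),\vol(\widehat S)\}$.
\end{proof}

\end{document}
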